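\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bS}{\mathbb S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Compressible viscoelastic flows with general memory and no stress
diffusion: Compactness and global weak solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
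\maketitle

\begin{abstract}
In rheology, the stress carried by a fluid particle is determined by the
deformations that the particle has undergone. In this work, we construct global
weak solutions with large data for three-dimensional compressible viscous fluids
of this type, without any diffusion of the stress. The extra stress is an
arbitrary functional of the history of the velocity gradient, subject to
continuity, local Lipschitz and growth conditions. The total pressure has to grow
at least quadratically, and vacuum is allowed. The class contains integral laws
of K-BKZ type with bounded strain measure and possibly nonintegrable memory, the
Doi model of rigid rods, and the corotational Oldroyd-B model, for which Lu and
Pokorn\'y had to assume a scalar stress. To treat these laws together, we attach
to each particle a Young measure on the space of histories. A tensorial form of
the effective viscous flux identity then yields a Volterra inequality, which
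forces the history to be deterministic.
\end{abstract}

\section{Introduction}

In rheology, hereditary stress laws describe fluids whose microstructure keeps a
record of past deformations. In this work, we study compressible flows of such
fluids, governed by
\begin{equation}\label{sys}
\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p^u=\dv\bS(\nabla u)+\dv\tau^u
\end{aligned}
\end{equation}
in a smooth bounded domain $\Omega\subset\R^3$, with $u=0$ on $\partial\Omega$.
Here $p^u$ is the pressure and
\[
\bS(\nabla u)=\mu(\nabla u+\nabla u^\top)+\lambda(\dv u)I,
\qquad \mu>0,\quad 3\lambda+2\mu\ge0 .
\]
Along the path $X(\cdot,y)$ of the particle starting at $y$, the extra stress is
given by a causal functional:
\begin{equation}\label{law}
\tau^u(t,X(t,y))=\tau\big(t,y,\kappa^u(\cdot,y)\big),\qquad
\kappa^u(s,y)=\nabla u(s,X(s,y)).
\end{equation}
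Our goal is to prove that \eqref{sys}--\eqref{law} has global weak solutions for
large data, under assumptions on $\tau$ that do not refer to any particular
differential or kinetic model.

Setting $\tau=0$ gives the barotropic Navier--Stokes equations. For a pressure
$\rho^\gamma$, weak solutions are due to Lions \cite{Lions} for $\gamma\ge9/5$
and to Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>3/2$; the
recent preprint \cite{LZ} reaches $\gamma>9/8$ in the whole space. For
incompressible viscoelastic fluids, Lions and Masmoudi obtained weak solutions of
the corotational Oldroyd model \cite{LM00} and of the Doi model \cite{LM07} by
propagating a defect measure; see \cite{Ma11,Ma13} for further laws. For
incompressible integral laws with bounded strain measure, Chupin \cite{Chupin}
proved global regularity on the two-dimensional torus.

The large-data theory of fluids that are both compressible and viscoelastic
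relies mostly on a spatial diffusion term in the constitutive equation; see
\cite{BT} for the Doi model, \cite{BS} for bead-spring chains, and \cite{BLS,BFM}
for rate-type laws. This term is many orders of magnitude smaller than the others
and is usually omitted in modeling \cite{LP}. The closest result without it is
that of Lu and Pokorn\'y \cite{LP}. They consider the corotational Oldroyd-B
model and assume that the stress is a multiple of the identity. The stress then
acts as a pressure, and the two-fluid techniques of \cite{VWY,NP} apply. We are
not aware of a large-data result in the literature for a tensor-valued stress in
this model, or for the compressible Doi and integral models without diffusion.

The obstruction lies in the effective viscous flux, which now reads
\[
(2\mu+\lambda)\dv u-p^u+\Delta^{-1}\dv\dv\tau^u .
\]
Oscillations of the density are thus driven nonlocally by those of the stress.
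The latter are driven by the whole past of $\nabla u$, which in turn feels the
oscillations of a pressure that is not known to be square integrable. A related
nonlocal term arises with anisotropic viscosity; it was handled for small
anisotropy in \cite{BJ} and for the Stokes system in \cite{BB}. For \eqref{law}
there is a further difficulty: in general, the stress solves no evolution
equation from which an equation for its defect could be derived.

We intend to measure the oscillations of the history itself. To each particle we
attach a Young measure on $L^2(0,T;\R^{3\times3})$. Any compactly supported
function of the history, multiplied by the density, solves the continuity
equation and so generates a test function for the momentum balance. These test
functions bound the variance of $\nabla u$ by the variances of the pressure and
of the stress, along almost every path. The first is absorbed by the monotonicity
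of the pressure, and the second depends only on the past. The argument uses the
commutator method of \cite{Lions}, the localization of operators of order zero on
oscillating sequences \cite{Tartar}, and the flow estimates of \cite{CDL}. As in
\cite{BB}, the defect of the density is measured by the pressure potential.
Lagrangian variables were used for the compressible Stokes system in
\cite{Szlenk}.

The paper is organized as follows. Section~\ref{sec:model} presents the models of
interest. Section~\ref{sec:prelim} collects the facts on particle paths and on
the pressure that we need. In Section~\ref{sec:comp}, we state the assumptions
and prove compactness. Solutions are constructed in Section~\ref{sec:exist}. The
main results are Theorems~\ref{thm:comp} and~\ref{thm:main}, and their
consequences for the models are given in Corollary~\ref{cor}.

\section{Viscoelastic modeling using hereditary stress laws}\label{sec:model}

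The polymer number density $\eta$ is carried by the flow. We assume
$0\le\eta_0\le C\rho_0$ and set $c=\eta_0/\rho_0$, so that $\eta=c(y)\rho$ along
the path starting at $y$. As in \cite{BS,BLS}, the pressure is
$a\rho^{\gamma_0}+\mathfrak z\eta^2$ with $a>0$ and $\mathfrak z\ge0$. We require
that
\begin{equation}\label{pcond}
\text{either}\quad\gamma_0\ge2,\qquad\text{or}\quad
1<\gamma_0<2,\ \ \mathfrak z>0,\ \ \inf_{\{\rho_0>0\}}c>0,
\end{equation}
and we put $\gamma=\max\{\gamma_0,2\}$. The part of the polymer pressure that is
linear in $\eta$ is counted in the extra stress: any constant multiple of
$\eta I$ may be added to the first three laws below. We write $D$ and $W$ for the
symmetric and skew parts of the velocity gradient, and $\lambda_0>0$ for a
relaxation time.

\medskip\noindent\emph{Integral laws.}
Along a path, let $F(t,s)$ solve $\partial_tF=\kappa F$, $F(s,s)=I$, with
$\kappa=0$ for negative times. The stress is
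\begin{equation}\label{M1}
\tau=\rho\int_{(0,\infty)}\Sigma\big(F(t,t-s)\big)\,\mathfrak m(ds),
\qquad \int_{(0,\infty)}\min\{1,s^\alpha\}\,\mathfrak m(ds)<\infty,
\end{equation}
where $\mathfrak m$ is a nonnegative measure and $0\le\alpha<1/2$. The strain
measure $\Sigma$ is bounded and locally Lipschitz on $\{\det F>0\}$, with
$\Sigma(I)=0$. Bounded strain measures occur in the Wagner and
Papanastasiou--Scriven--Macosko models; see \cite{Chupin}. The case $\alpha=0$
covers every finite memory measure, while $\alpha>0$ admits the fractional
kernels $s^{-1-\alpha'}$ with $0<\alpha'<\alpha$.

\medskip\noindent\emph{Rigid rods.}
The Doi model of \cite{BT} without translational diffusion is
\begin{equation}\label{M2}
\begin{gathered}
\partial_tf+\dv(fu)+\dv_\omega\big((I-\omega\otimes\omega)\nabla u\,\omega f\big)
=\Delta_\omega f,\\
\tau=\int_{S^2}(3\,\omega\otimes\omega-I)f\,d\omega .
\end{gathered}
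\end{equation}
We take $f_0\ge0$ with $f_0(y,\cdot)\in L^2(S^2)$ for a.e.\ $y$ and
$\int_{S^2}f_0\,d\omega=\eta_0$.

\medskip\noindent\emph{Corotational laws.}
Before the restriction to scalar matrices, the law considered in \cite{LP} is
\begin{equation}\label{M3}
\partial_t\tau+\dv(u\tau)-(W\tau-\tau W)=\frac{1}{2\lambda_0}(k\eta I-\tau),
\qquad |\tau_0|\le C\rho_0,
\end{equation}
with a constant $k$. To include the production of stress by $D$, we also consider
\begin{equation}\label{M4}
\partial_t\tau+\dv(u\tau)+\frac12\Big(\frac{\rho G'(\rho)}{G(\rho)}-1\Big)\tau\dv u
-(W\tau-\tau W)+\frac{\tau}{\lambda_0}=2G(\rho)D .
\end{equation}
The modulus $G\in C^1(0,\infty)$ satisfies $0<G(r)\le C\min\{1,r\}$ and
$|rG'(r)|\le CG(r)$. The term with $\dv u$ makes $|\tau|^2/(4G)$ the stored
energy. We take $\tau_0$ symmetric, zero where $\rho_0=0$, and with
$|\tau_0|^2/G(\rho_0)\in L^1(\{\rho_0>0\})$. For constant density, \eqref{M4} is
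the law of \cite{LM00}.

Table~\ref{tab} summarizes these models. Its last column gives the assumption of
Section~\ref{sec:ass} under which the energy inequality is obtained.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c||c|c|}
\hline
Model & Law & Range of $\gamma$ & Energy inequality\\
\hline\hline
Integral, finite memory measure & \eqref{M1} & $\gamma\ge2$ & \eqref{A4alt}\\
Integral, fractional memory & \eqref{M1} & $\gamma\ge2/(1-2\alpha)$ & \eqref{A4alt}\\
Doi & \eqref{M2} & $\gamma\ge2$ & \eqref{A4alt}\\
Corotational Oldroyd-B & \eqref{M3} & $\gamma\ge2$ & \eqref{A4alt}\\
Corotational, with production & \eqref{M4} & $\gamma\ge2$ & \eqref{A4}\\
\hline
\end{tabular}
\caption{Stress laws covered by Theorem~\ref{thm:main}}\label{tab}
\end{table}

\section{Notation and preliminary theoretical results}\label{sec:prelim}

We fix $T>0$ and write $Q_t=(0,t)\times\Omega$, $Q=Q_T$, and $L^qL^s$ for
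$L^q(0,T;L^s(\Omega))$. The symbol $C_wL^s$ stands for the weakly continuous maps
from $[0,T]$ to $L^s(\Omega)$. We use $(\nabla u)_{ij}=\partial_ju^i$, and fields
on $Q$ are extended by zero. Throughout, the data satisfy
\[
0\le\rho_0\in L^\infty(\Omega),\qquad\rho_0\not\equiv0,\qquad
\rho_0|u_0|^2\in L^1(\Omega).
\]
Particles are labeled by $y\in\Omega_0=\{\rho_0>0\}$, which carries the measure
$m=\rho_0\,dy$. Histories are elements of $\cK=L^2(0,T;\R^{3\times3})$, with norm
$\|\cdot\|$. The density produced by a history is
\[
r(t,y,\kappa)=\rho_0(y)\exp\Big(-\int_0^t\tr\kappa\,ds\Big).
\]
We call $(\rho,u)$ \emph{admissible} if $0\le\rho\in C_wL^2$,
$u\in L^2(0,T;H_0^1)$, $\rho(0)=\rho_0$, and the continuity equation holds in
$(0,T)\times\R^3$.

We recall from \cite{DL} that if $g\in C_wL^2$ solves
$\partial_tg+\dv(gu)=S\in L^1(Q)$ in $(0,T)\times\R^3$, then
$g\in C([0,T];L^1)$, the equation can be renormalized by $C^1$ functions with
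bounded derivative, and
\begin{equation}\label{DL}
\|g(t)\|_{L^1}\le\|g(0)\|_{L^1}+\|S\|_{L^1(Q)} .
\end{equation}
The first lemma gives a meaning to \eqref{law}, although neither $\dv u$ nor
$\rho$ is bounded.

\begin{lemma}[Particle paths]\label{lem:flow}
Let $(\rho,u)$ be admissible. There is a Borel map $X$, unique up to $m$-null
sets of labels, such that $X(\cdot,y)$ is an absolutely continuous solution of
$\dot X=u(t,X)$, $X(0,y)=y$, and $X(t)_\#m=\rho(t)\,dx$ for all $t$. Outside one
$m$-null set, all maps $X(t)$ are injective and $\kappa^u(\cdot,y)\in\cK$.
Moreover,
\begin{gather}
\rho(t,X(t,y))=r\big(t,y,\kappa^u(\cdot,y)\big)
\quad\text{for all $t$ and $m$-a.e.\ $y$},\label{dens}\\
\int_{\Omega_0}\int_0^t\frac{|\kappa^u|^2}{r}\,ds\,dm\le\int_{Q_t}|\nabla u|^2 .
\label{kap}
\end{gather}
Finally, $m\{\|\kappa^u\|>R\}\to0$ as $R\to\infty$, uniformly over pairs for
which $\rho$ and $\nabla u$ are bounded in $L^2(Q)$.
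\end{lemma}

\begin{proof}
Take the precise representative of $u(t,\cdot)$, and let $U(t,\cdot)$ be a
suitable multiple of the maximal function of $|\nabla u(t,\cdot)|$. Then
$U\in L^2((0,T)\times\R^3)$ and, for a.e.\ $t$ and all $x\ne x'$,
\begin{equation}\label{LL}
|u(t,x)-u(t,x')|\le|x-x'|\big(U(t,x)+U(t,x')\big);
\end{equation}
see \cite{CDL}. Since $\rho|u|^2\in L^1(Q)$, the superposition principle
\cite[Theorem 8.2.1]{AGS} gives a measure on integral curves of $u$ with time
marginals $\rho(t)\,dx$. As $\rho U\in L^1(Q)$, it is concentrated on a
$\sigma$-compact set of curves along which $U$ is integrable. By \eqref{LL} and
Gr\"onwall's inequality, two integral curves along which $U$ is integrable
coincide if they meet. This proves existence, uniqueness and injectivity. Also
$\kappa^u(\cdot,y)\in L^1(0,T)$ for $m$-a.e.\ $y$, because
$\rho\nabla u\in L^1(Q)$.

To prove \eqref{dens}, put $b=\rho/(1+\rho)$ and $S=-b(1-b)\dv u$.
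Renormalization gives $\partial_t(\rho b)+\dv(\rho bu)=\rho S$. Let $S_k$ be the
truncation of $S$ at height $k$, and let
\[
B_k(t)\,dx=X(t)_\#\Big[\Big(b(0,y)+\int_0^tS_k(s,X(s,y))\,ds\Big)m\Big].
\]
Then $|B_k|\le C_k\rho$ and $\partial_tB_k+\dv(B_ku)=\rho S_k$. By \eqref{DL},
$B_k(t)\to(\rho b)(t)$ in $L^1$. Since $X(t)$ is injective, it follows that
$b(t,X)=b(0,y)+\int_0^tS(s,X)\,ds$. Thus $\dot b=-b(1-b)\tr\kappa^u$ along the
path, and integrating this equation gives \eqref{dens}.

Inequality \eqref{kap} is now a change of variables. The remaining claims follow
from \eqref{kap}, from
$\int\|\kappa^u\|_{L^1(0,T)}\,dm=\int_Q\rho|\nabla u|$, and from
\[
\|\kappa\|^2\le\|\rho_0\|_{L^\infty}\,e^{\sqrt3\|\kappa\|_{L^1(0,T)}}
\int_0^T\frac{|\kappa|^2}{r}\,dt .\qedhere
\]
\end{proof}

Given a Borel functional $A(t,y,\kappa)$, we define the field $A^u$ by
$A^u(t,X(t,y))=A(t,y,\kappa^u(\cdot,y))$, and by $A^u=0$ where $\rho=0$. In
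particular $r^u=\rho$, and $dx=dm/r$ on $\{\rho>0\}$.

\begin{lemma}[Stability of the paths]\label{lem:stab}
Let $(\rho_n,u_n)$ be admissible, with $\rho_nu_n\in C_wL^{4/3}$. Assume that
\[
\|\rho_n\|_{L^\infty L^2}+\|\rho_n|u_n|^2\|_{L^\infty L^1}
+\|\nabla u_n\|_{L^2(Q)}+\|\partial_t(\rho_nu_n)\|_{L^2(0,T;H^{-3})}\le C .
\]
Along a subsequence, $\rho_n\to\rho$ in $C_wL^2$, $u_n\wto u$ in
$L^2(0,T;H_0^1)$ and $\rho_nu_n\to\rho u$ in $C_wL^{4/3}$, with $(\rho,u)$
admissible. Furthermore,
\begin{equation}\label{strong}
\sqrt{\rho_n}\,(u_n-u)\to0\ \text{ in }L^2(Q),\qquad
\max_t|X_n-X|\to0\ \text{ in $m$-measure}.
\end{equation}
\end{lemma}

\begin{proof}
The first assertions follow from the Arzel\`a--Ascoli theorem and the compact
embedding of $L^{4/3}$ into $H^{-1}$, which makes $\rho_n$ and $\rho_nu_n$
converge strongly in $L^2(0,T;H^{-1})$. Therefore the integrals over $Q$ of
$\rho_n|u_n|^2$, $\rho_nu_n\cdot u$ and $\rho_n|u|^2$ all tend to that of
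$\rho|u|^2$. This is the first part of \eqref{strong}. By \eqref{LL} for $u$,
\[
\max_t|X_n-X|\le\int_0^T|u_n-u|(t,X_n)\,dt\;
\exp\int_0^T\big(U(t,X_n)+U(t,X)\big)\,dt .
\]
The first factor tends to zero in $L^1(m)$, and the exponent is bounded in
$L^1(m)$.
\end{proof}

We also need the usual pressure estimate \cite{Lions,FNP}, in a form that does
not depend on the pressure law.

\begin{lemma}[Integrability of the pressure]\label{lem:press}
Let $(\rho,u)$ be admissible and solve
$\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla\Pi=\dv\mathbb F$ in $Q$, where
$0\le\Pi\in L^q(Q)$ for some $q>1$. If the norms of $\rho$ in $L^\infty L^2$, of
$\rho|u|^2$ in $L^\infty L^1$, of $\nabla u$ and $\mathbb F$ in $L^2(Q)$, and of
$\Pi$ in $L^1(Q)$ are at most $M$, then
$\int_Q\Pi\rho^{1/12}\le C(M,T,\Omega)$.
\end{lemma}

\begin{proof}
Let $\mathfrak B$ be the Bogovskii operator, composed with subtraction of the
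mean. For $1<s<\infty$, it maps $L^s$ into $W_0^{1,s}$, and
$\|\mathfrak B\dv F\|_{L^s}\le C\|F\|_{L^s}$ for fields with zero normal trace
\cite[Chapter 3]{NS}. Let $b\ge0$ be a smooth bounded truncation of
$(1+r)^{1/12}-1$, with $b+|rb'|\le C(1+r)^{1/12}$. Then $\mathfrak Bb(\rho)$ is
bounded in $L^\infty(0,T;W^{1,24})$, and
\[
\partial_t\mathfrak Bb(\rho)=-\mathfrak B\dv(b(\rho)u)
+\mathfrak B\big((b(\rho)-\rho b'(\rho))\dv u\big)
\]
is bounded in $L^2L^3$, uniformly in the truncation. We test with
$\psi(t)\mathfrak Bb(\rho)$, where $\psi\in C_c^\infty(0,T)$, $0\le\psi\le1$ and
$\int|\psi'|\le2$. Since $\rho u$ is bounded in $L^2L^{3/2}\cap L^\infty L^1$ and
$\rho u\otimes u$ in $L^1L^{6/5}$, we get $\int_Q\psi\,\Pi\,b(\rho)\le C$. It
remains to let $\psi\uparrow1$ and to remove the truncation.
\end{proof}

\section{Compactness analysis}\label{sec:comp}

\subsection{Assumptions on the constitutive laws}\label{sec:ass}

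We assume that the pressure has the form
\begin{equation}\label{A0}\tag{$\mathcal A_0$}
p(y,r)=\sum_{j=1}^Ja_j(y)r^{\gamma_j},\qquad
1<\gamma_j\le\gamma_J=\gamma,\quad\gamma\ge2,\quad\inf a_J>0,
\end{equation}
with bounded Borel functions $a_j\ge0$. We view $p$ as a functional through
$r=r(t,y,\kappa)$. The internal energy
$e=\sum_ja_jr^{\gamma_j-1}/(\gamma_j-1)$ satisfies, along every history,
\begin{equation}\label{edot}
\dot e=-\frac pr\tr\kappa .
\end{equation}
The stress is a Borel map $\tau:[0,T]\times\Omega_0\times\cK\to\R^{3\times3}$,
continuous in $t$. We first assume that, for every $y$,
\begin{equation}\label{A1}\tag{$\mathcal A_1$}
\kappa_n\wto\kappa\ \text{ in }\cK\quad\Longrightarrow\quad
\tau(\cdot,y,\kappa_n)\to\tau(\cdot,y,\kappa)\ \text{ in }C[0,T].
\end{equation}
Next, whenever $\kappa$ and $\kappa'$ have norm at most $R$ in $L^2(0,t)$, we
require
\begin{equation}\label{A2}\tag{$\mathcal A_2$}
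|\tau(t,y,\kappa)-\tau(t,y,\kappa')|\le C(y,R)\,\|\kappa-\kappa'\|_{L^2(0,t)} .
\end{equation}
This contains causality. Nothing is assumed about the size of $C(y,R)$. Finally,
for some $H\in L^1(m)$ with $1\le H<\infty$,
\begin{equation}\label{A3}\tag{$\mathcal A_3$}
|\tau|^2\le C\,\frac{r^2}{1+r}\big(H(y)+r^{\gamma-1}+Z\big),\qquad
Z=\int_0^t\frac{|\kappa|^2}{1+r}\,ds .
\end{equation}
In particular, \eqref{A3} holds if $|\tau|\le Cr$. By \eqref{kap}, it implies for
$0<\eps\le1$ that
\begin{equation}\label{taubd}
\int_\Omega|\tau^u(t)|^2+\frac1\eps\int_{\{\rho(t)\le\eps\}}|\tau^u(t)|^2
\le C\Big(1+\int_\Omega\rho(t)^\gamma+\int_{Q_t}|\nabla u|^2\Big).
\end{equation}
These assumptions suffice for existence. For the energy inequality, we need one
of two alternatives.
\begin{itemize}
\item The law is passive: for some $0\le\Psi_0\in L^1(m)$ and all $t,y,\kappa$,
\begin{equation}\label{A4}\tag{$\mathcal A_4$}
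\int_0^t\frac{\tau:\kappa}{r}\,ds\ge-\Psi_0(y).
\end{equation}
\item The law is sublinear: for every $\eps>0$ there is $C_\eps$ such that
\begin{equation}\label{A4alt}\tag{$\mathcal A_4^{\rm alt}$}
|\tau|^2\le\eps\,r(H+Z)+C_\eps(1+r^\gamma).
\end{equation}
\end{itemize}

A \emph{weak solution} is an admissible pair with $\rho\in L^\infty L^\gamma$,
$\rho|u|^2\in L^\infty L^1$, $\rho u\in C_wL^{4/3}$ and
$(\rho u)(0)=\rho_0u_0$, which satisfies the momentum equation in \eqref{sys} in
the sense of distributions. Its energy is
\[
E(t)=\int_\Omega\frac{|\rho u|^2}{2\rho}(t)\,dx+\int_\Omega(\rho e^u)(t)\,dx ,
\]
and the energy inequality reads
\begin{equation}\label{EI}
E(t)+\int_{Q_t}\big(\bS(\nabla u)+\tau^u\big):\nabla u\le E(0),
\qquad0\le t\le T .
\end{equation}

\subsection{Compactness of approximate solutions}

For a sequence of admissible pairs, we write $\kappa_n$, $p_n$, $\tau_n$ in place
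of $\kappa^{u_n}$, $p^{u_n}$, $\tau^{u_n}$. The following result allows for the
two perturbations used in Section~\ref{sec:exist}. With $K_n=\delta_0$ and
$R_n=0$, it expresses the weak sequential stability of \eqref{sys}.

\begin{theorem}\label{thm:comp}
Let \eqref{A0}--\eqref{A3} hold. Let $(\rho_n,u_n)$ be admissible pairs with
$\rho_nu_n\in C_wL^{4/3}$, $(\rho_nu_n)(0)=\rho_0u_0$ and
\begin{equation}\label{bounds}
\|\rho_n\|_{L^\infty L^\gamma}+\|\rho_n|u_n|^2\|_{L^\infty L^1}
+\|\nabla u_n\|_{L^2(Q)}+\|\rho_n\|_{L^{\gamma+1/12}(Q)}\le C,
\end{equation}
which solve
\begin{equation}\label{mom}
\partial_t(\rho_nu_n)+\dv(\rho_nu_n\otimes u_n)
=\dv\big(\bS(\nabla u_n)-p_nI+K_n*\tau_n+R_n\big)\quad\text{in }Q .
\end{equation}
Here $K_n$ are probability measures on $\R^4$ whose supports shrink to the
origin, and $R_n$ is bounded in $L^\infty L^1$ and tends to zero in $L^q(Q)$ for
some $q>1$.

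Then a subsequence converges, as in Lemma~\ref{lem:stab}, to a weak solution
$(\rho,u)$, and
\[
(\rho_n,p_n,\tau_n)\to(\rho,p^u,\tau^u)\quad\text{strongly in }L^1(Q).
\]
Moreover, $A(y,\kappa_n)\to A(y,\kappa^u)$ in $m$-measure for every real Borel
functional $A$ that is weakly sequentially continuous in $\kappa$.
\end{theorem}

\begin{proof}
By \eqref{taubd}, $\tau_n$ is bounded in $L^\infty L^2$. The pressure $p_n$ is
bounded in $L^\infty L^1$ and in $L^q(Q)$, after decreasing $q>1$ if necessary.
Thus Lemma~\ref{lem:stab} applies. Let $X$ be the flow of the limit. A star
denotes evaluation along it: $\kappa^*=\kappa^u(\cdot,y)$,
$r^*=r(t,y,\kappa^*)$, and so on. We identify $(t,y)$ with the point
$(t,X(t,y))$ of $\{\rho>0\}$; this identification preserves null sets. A bar
denotes a weak limit, taken along a further subsequence when needed.

\subsubsection*{A Young measure on histories}
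Let $\cZ=\{z=(\kappa,\ell)\in\cK\times[0,\infty):\|\kappa\|\le\ell\}$, with the
metric
\[
\max_t\Big|\int_0^t(\kappa-\kappa')\,ds\Big|+|\ell-\ell'| .
\]
Convergence in $\cZ$ means weak convergence of $\kappa$ and convergence of
$\ell$, and the sets $\{\ell\le R\}$ are compact. Hence $\cZ$ is a locally
compact Polish space. For fixed $(t,y)$, the functionals $r$, $p$, $\tau$ are
continuous on it. We fix a Borel version of $(t,z)\mapsto\kappa(t)$.

By Lemma~\ref{lem:flow}, the maps $z_n=(\kappa_n,\|\kappa_n\|)$ are tight. The
fundamental theorem on Young measures \cite{Balder} gives a subsequence and
probability measures $\nu_y$ on $\cZ$ such that
\[
\int F(y,z_n(y))\,dm\to\int\E[F]\,dm,\qquad \E[F]:=\int_\cZ F(y,z)\,d\nu_y(z),
\]
for all bounded Borel $F$ that are continuous in $z$. The corresponding $\liminf$
inequality holds if $F\ge0$ is lower semicontinuous in $z$. In particular,
\eqref{kap} gives
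\begin{equation}\label{fin}
\E\int_0^T\frac{|\kappa|^2}{r}\,dt<\infty\qquad\text{for $m$-a.e.\ }y .
\end{equation}
For a function $A(t,y,z)$, let $A_n$ be the field with
$A_n(t,X_n(t,y))=A(t,y,z_n(y))$, equal to zero where $\rho_n=0$. If $A$ is
bounded and continuous in $z$, and $\Phi\in C_c(\cZ)$, then
\begin{equation}\label{rep}
\rho_nA_n\wto\rho\,\E[A],\qquad
\rho_n\Phi_n\nabla u_n\wto\rho\,\E[\Phi\,\kappa(t)] ,
\end{equation}
with limits equal to zero on $\{\rho=0\}$. Indeed, test with
$\zeta\in C_c^\infty(Q)$, pass to the variable $y$, and replace $X_n$ by $X$
using \eqref{strong}. For the second limit, observe that
$z\mapsto\Phi(z)\int_0^T\kappa(t)\zeta(t,X(t,y))\,dt$ is bounded and continuous.

We pass from averages with respect to mass to averages with respect to volume by
setting
\[
\av{A}=\E\Big[\frac{r^*}{r}A\Big],\qquad\theta=1-\av1 .
\]
Taking $A=1/\max\{r,\eps\}$ in \eqref{rep} and letting $\eps\searrow0$ shows that
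$\theta\ge0$ a.e. Let $F$ be bounded and Lipschitz, with $F(0)=0$. If
$A=F(r,p,\tau)/\max\{r,\eps\}$, then \eqref{taubd} gives
\[
\|F(\rho_n,p_n,\tau_n)-\rho_nA_n\|_{L^1(Q)}
\le C\int_{\{\rho_n\le\eps\}}(\rho_n+p_n+|\tau_n|)\le C\sqrt\eps .
\]
It follows that $(\rho_n,p_n,\tau_n)$ generates the Young measure
\begin{equation}\label{YM}
F\mapsto\av{F(r,p,\tau)}+\theta F(0)\ \text{ on }\{\rho>0\},\qquad
\delta_0\ \text{ on }\{\rho=0\}.
\end{equation}
Thus $\bar p=\av p$, and the variances of the pressure and of the stress are
\[
V_p=\av{p^2}-\av p^2\in[0,\infty],\qquad V_\tau=\av{|\tau|^2}-|\av\tau|^2 .
\]
Since $\tau_n$ is bounded in $L^2(Q)$, we have $V_\tau\in L^1(Q)$. Hence
$V_\tau(\cdot,y)\in L^1(0,T)$ for a.e.\ $y$.

\subsubsection*{A flux identity}
Fix $\Phi\in C_c(\cZ;\R^{3\times3})$, and let $g_n=\rho_n\Phi_n$. On the support
of $\Phi$, the density $r$ is bounded, so $|g_n|\le C\min\{1,\rho_n\}$. Since
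$g_n(t)\,dx=X_n(t)_\#(\Phi(z_n)m)$, each entry of $g_n$ solves the continuity
equation with velocity $u_n$ in $(0,T)\times\R^3$. Consequently
$h_n:=g_n-\bar g\to0$ in $C_wL^s$ for all $1<s<\infty$. By \eqref{strong},
$g_n(u_n-u)$ tends to zero in $L^2(Q)$. As it is bounded in $L^2L^6$, it also
tends to zero in $L^2L^3$. Therefore $\bar g$ solves the continuity equation with
velocity $u$, and
\begin{equation}\label{hn}
\partial_th_n+\partial_k(u^kh_n)=-\partial_k\big((u_n-u)^kg_n\big).
\end{equation}

On $\R^3$, define the Fourier multipliers
\[
\mathcal L=-\dv\bS(\nabla\cdot),\qquad\cG=-(I+\mathcal L)^{-1}\dv,\qquad
\cB=\nabla\cG .
\]
The symbols of $\cG$ and $\cB$ are smooth, of orders $-1$ and $0$. Thus $\cB$ is
bounded on $L^s$, and its commutator with a function in $C_c^\infty(\R^3)$ is of
order $-1$, hence compact from $L^s(\Omega)$ to $L^s(\Omega)$. The function
$w_n=\cG h_n$ tends to zero uniformly on $\ol Q$, and $\nabla w_n=\cB h_n$ is
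bounded in $L^\infty L^s$ for all $s<\infty$. Also $\partial_tw_n\in L^2L^6$. By
density, we may test \eqref{mom} with $\zeta w_n$, where
$\zeta\in C_c^\infty(Q)$.

We first show that the inertial terms vanish in the limit. Those containing a
derivative of $\zeta$ do so because $w_n\to0$ uniformly. By \eqref{hn}, the
others involve
\[
\partial_tw_n+(u_n\cdot\nabla)w_n=[u^k,\partial_k\cG]h_n
-\partial_k\cG\big((u_n-u)^kg_n\big)+\big((u_n-u)\cdot\nabla\big)w_n .
\]
The first term on the right tends to zero in $L^2L^3$. Indeed, this holds with
$v\in C_c^\infty(Q)$ in place of $u$, by compactness of the commutator, and the
error is at most $C\|u-v\|_{L^2L^6}$. The second term also tends to zero in
$L^2L^3$. Both are paired with $\rho_nu_n$, which is bounded in $L^2L^{3/2}$. The
third term contributes at most
\[
C\|\sqrt{\rho_n}u_n\|_{L^2L^{12/5}}\,\|\sqrt{\rho_n}(u_n-u)\|_{L^2(Q)}\,
\|\nabla w_n\|_{L^\infty L^{12}}\to0 .
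\]
For the viscous term, we use that $h_n$ and $\nabla w_n$ tend to zero in
$L^2(0,T;H^{-1})$, and that $\mathcal Lw_n=-\dv h_n-w_n$:
\[
\int_Q\bS(\nabla u_n):\nabla(\zeta w_n)
=\int_Q\bS(\nabla w_n):\nabla(\zeta u_n)+o(1)
=\int_Q\zeta\,h_n:\nabla u_n+o(1).
\]
The contribution of $R_n$ tends to zero. In the stress term, we move the
convolution onto the test function. With $\check K_n$ the reflection of $K_n$ and
$\mathbb V_n=\check K_n*\cB h_n$, this term equals
$\int_Q\zeta\,\tau_n:\mathbb V_n+o(1)$. Since $\zeta$ is arbitrary, we obtain
\begin{equation}\label{flux}
\ol{h:\nabla u}=\ol{p\tr\cB h}-\ol{\tau:\mathbb V}\qquad\text{a.e.\ in }Q .
\end{equation}

Although $\cB$ is nonlocal, the right-hand side can be estimated pointwise. As
$\zeta\cB h_n-\cB(\zeta h_n)\to0$ in $L^2(Q)$, we have
$\int\zeta^2\ol{|\cB h|^2}\le C\int\zeta^2\ol{|h|^2}$ for all $\zeta$. Together
with Jensen's inequality, this gives
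\[
\ol{|\mathbb V|^2}\le\ol{|\cB h|^2}\le C\,\ol{|h|^2}\qquad\text{a.e.}
\]
The sequences $\cB h_n$ and $\mathbb V_n$ tend weakly to zero and are bounded in
every $L^s(Q)$, $s<\infty$. The products in \eqref{flux} are therefore
equi-integrable, and their limits are covariances with respect to the joint Young
measures. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\big|\ol{\tau:\mathbb V}\big|^2\le CV_\tau\,\ol{|h|^2},\qquad
\big|\ol{p\tr\cB h}\big|^2\le CV_p\,\ol{|h|^2}\quad\text{where }V_p<\infty .
\end{equation}

\subsubsection*{Variance estimates}
Put $\psi=r\Phi$. From \eqref{rep}, we have on $\{\rho>0\}$
\[
\ol{h:\nabla u}=\av{\psi:(\kappa-\kappa^*)},\qquad
\ol{hp}=\av{\psi\,(p-\bar p)},\qquad
\ol{|h|^2}=\av{|\psi|^2}-|\av\psi|^2 ,
\]
where $\kappa$ and $\kappa^*$ are evaluated at time $t$. We let $\Phi$ run
through a countable family that approximates every element of $C_c(\cZ)$
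uniformly, with supports in a common compact set. Then, for a.e.\ $(t,y)$, the
estimates below hold for all $\Phi$ at once. Since $r(t,y,\cdot)$ is positive and
continuous, they hold for all $\psi\in C_c(\cZ)$.

First let $\Phi$ be a scalar multiple of $I$, and put $\mu_1=2\mu+\lambda$. For a
scalar function $\phi$,
\[
\tr\cB(\phi I)=\mu_1^{-1}\big(\phi-(I-\mu_1\Delta)^{-1}\phi\big),
\]
and the last operator is compact. With
$\mathcal F=\mu_1\tr(\kappa-\kappa^*)-(p-\bar p)$, relations \eqref{flux} and
\eqref{CS} give, for scalar $\psi$,
\begin{equation}\label{dual}
|\av{\psi\mathcal F}|^2\le CV_\tau\big(\av{\psi^2}-\av\psi^2\big).
\end{equation}
By duality in $L^2$ of the finite measure $(r^*/r)\nu_y$, we get
$\av{\mathcal F^2}\le CV_\tau$, and \eqref{dual} extends to all square integrable
$\psi$. In view of \eqref{fin}, this shows that $V_p<\infty$. We may thus take
$\psi=p$. Since $\av{p(p-\bar p)}=V_p$, Young's inequality yields
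\begin{equation}\label{I}
\mu_1\av{p\tr(\kappa-\kappa^*)}\ge\tfrac12V_p-CV_\tau .
\end{equation}
For general $\Phi$, relations \eqref{flux} and \eqref{CS} now give
$|\av{\psi:(\kappa-\kappa^*)}|^2\le C(V_p+V_\tau)\av{|\psi|^2}$. Hence
\begin{equation}\label{II}
\av{|\kappa-\kappa^*|^2}\le C(V_p+V_\tau).
\end{equation}

From now on, we fix $y$ outside a null set. The function $r^*$ is continuous and
positive on $[0,T]$, and $C_y$ denotes constants that depend on $y$ but not on
$t$ or $z$.

\subsubsection*{The defect of the internal energy}
By \eqref{fin} and the bound on $\mathcal F$, we have
$\int_0^T\av{(p-\bar p)^2}\,dt<\infty$. In particular,
$\int_0^T(p-\bar p)^2r^*/r\,dt$ is finite for at least one history. Along it, $p$
and $r/r^*$ are bounded, so $\bar p\in L^2(0,T)$. We conclude that
$\int_0^T\av{p^2}\,dt<\infty$, and hence that
$\E\int_0^Tp|\kappa|/r\,dt<\infty$. By \eqref{edot}, the function
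$\mathcal E=\E[e]-e^*$ is therefore absolutely continuous, with
$\mathcal E(0)=0$ and
\begin{equation}\label{Edot}
r^*\dot{\mathcal E}=-\av{p\tr(\kappa-\kappa^*)}-(\bar p-p^*)\tr\kappa^* .
\end{equation}
Let $d_j=\av{r^{\gamma_j}}-(r^*)^{\gamma_j}$. Then
$r^*\mathcal E=\sum_ja_jd_j/(\gamma_j-1)$ and $\bar p-p^*=\sum_ja_jd_j$. Since
$\av r=r^*$ and $\av1=1-\theta$,
\[
d_j=\big\langle r^{\gamma_j}-(r^*)^{\gamma_j}
-\gamma_j(r^*)^{\gamma_j-1}(r-r^*)\big\rangle
+(\gamma_j-1)\,\theta\,(r^*)^{\gamma_j}\ge0 .
\]
For $j=J$, the integrand is bounded below by a positive multiple of
$|r-r^*|^\gamma$, because $\gamma\ge2$. Thus
\begin{equation}\label{coerc}
0\le\bar p-p^*\le(\gamma-1)r^*\mathcal E,\qquad
\theta+\av{|r-r^*|^\gamma}\le C_y\mathcal E .
\end{equation}
Inserting this and \eqref{I} into \eqref{Edot}, we obtain
\begin{equation}\label{III}
\dot{\mathcal E}+C_y^{-1}V_p\le C_yV_\tau+C|\kappa^*|\,\mathcal E .
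\end{equation}

\subsubsection*{The Volterra inequality}
For $\kappa\in\cK$, let $\Lambda(t)=\int_0^t|\kappa-\kappa^*|^2/r\,ds$. We claim
that, for all $t$ and all histories,
\begin{equation}\label{lip}
|\tau-\tau^*|^2\le C_y\big(|r-r^*|^\gamma+r\Lambda\big).
\end{equation}
The derivative of $\sqrt{r^*/r}$ is
$\frac12\sqrt{r^*/r}\,\tr(\kappa-\kappa^*)$, so that
\begin{equation}\label{jac}
\big|\sqrt{r^*/r}-1\big|\le C_y\sqrt\Lambda .
\end{equation}
Choose $\eps_y>0$ such that the right-hand side is at most $1/2$ when
$\Lambda\le\eps_y$. If $\Lambda(t)\le\eps_y$, then $r$ and $r^*$ are comparable
on $[0,t]$. Hence $\|\kappa-\kappa^*\|_{L^2(0,t)}^2\le C_y\Lambda(t)\le C_y$, and
\eqref{A2} gives \eqref{lip}. If $\Lambda(t)>\eps_y$, we use \eqref{A3} with
$Z\le2\Lambda+2\|\kappa^*\|^2$ to get
\[
|\tau-\tau^*|^2\le C_y\big(1+r+r\Lambda+|r-r^*|^\gamma\big).
\]
By \eqref{jac}, $1\le C_yr(1+\Lambda)$. Thus $1+r\le C_yr\Lambda$ in this case,
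and \eqref{lip} follows again.

Let $\mathcal N=\E[\Lambda]$, which is finite by \eqref{fin}. The variance is the
least mean square deviation from a constant. So \eqref{YM}, \eqref{coerc} and
\eqref{lip} give
\[
V_\tau\le\av{|\tau-\tau^*|^2}+\theta|\tau^*|^2\le C_y(\mathcal E+\mathcal N).
\]
By \eqref{II}, $\dot{\mathcal N}\le C_y(V_p+V_\tau)$. We add a small multiple
$\delta_y$ of this inequality to \eqref{III}, so that $V_p$ is absorbed:
\[
\frac{d}{dt}(\mathcal E+\delta_y\mathcal N)
\le C_y(1+|\kappa^*|)(\mathcal E+\delta_y\mathcal N).
\]
Both functions are nonnegative and vanish at $t=0$. By Gr\"onwall's inequality,
$\mathcal N=0$, that is, $\kappa=\kappa^*$ holds $\nu_y$-almost surely.

\subsubsection*{Passing to the limit}
It follows that $r=r^*$ almost surely and $\theta=0$. The Young measure
\eqref{YM} is then the Dirac mass at $(\rho,p^u,\tau^u)$. This gives convergence
in measure, and by equi-integrability in $L^1(Q)$. By \eqref{strong},
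$\rho_nu_n\otimes u_n\wto\rho u\otimes u$, so we can pass to the limit in
\eqref{mom}. The initial momentum is preserved by the convergence in
$C_wL^{4/3}$. The last assertion follows by testing the Young measure with
$\min\{1,|A(y,\kappa)-A(y,\kappa^*)|\}$.
\end{proof}

\begin{remark}[On the velocity gradient]
We do not claim that $\nabla u_n$ converges strongly. The measure $\nu_y$ records
only weak limits in time along the paths. Faster oscillations may persist, but by
\eqref{A1} they do not affect the stress.
\end{remark}

\section{Vanishing regularization limits}\label{sec:exist}

In this section, we construct solutions by applying Theorem~\ref{thm:comp} twice.
Our starting point is the existence theorem of \cite{FNP}, in the version with a
nonvolume force given in \cite[Theorem 7.7]{NS}. It states the following. Let
$\beta>3/2$, $\delta>0$ and $g\in L^\infty(Q)$, and take any initial density and
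momentum of finite energy. Then the barotropic system with pressure
$\delta\rho^\beta$, force $g$ and no-slip condition has a weak solution with
\[
\rho\in C_wL^\beta\cap L^{5\beta/3-1}(Q),\qquad u\in L^2(0,T;H_0^1),\qquad
\rho u\in C_wL^{2\beta/(\beta+1)} .
\]
The continuity equation holds in $(0,T)\times\R^3$, and
$E(t)+\int_{Q_t}\bS(\nabla u):\nabla u\le E(0)+\int_{Q_t}g\cdot u$. By weak lower
semicontinuity, this inequality holds for every $t$.

\subsection{Stresses dominated by the pressure}

\begin{proposition}\label{prop}
Let $p=\delta r^\beta$ with $\delta>0$ and $\beta\ge2$. Let $\tau$ satisfy
\eqref{A1}, \eqref{A2} and $|\tau|\le C(r+r^{\beta/2})$. Then there is a weak
solution with $\rho\in L^{\beta+1/12}(Q)$ that satisfies \eqref{EI}.
\end{proposition}

\begin{proof}
Note that \eqref{A0} and \eqref{A3} hold with $\gamma=\beta$. We use a retarded
mollification, as in \cite{CKN}. Let $t_j=jT/n$, and let $K_n$ be a smooth
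probability density with compact support in $(T/n,2T/n)\times\{|x|<1/n\}$.
Suppose that $(\rho_n,u_n)$ has been constructed on $[0,t_j]$. By
Lemma~\ref{lem:flow} and causality, $\tau_n$ is defined on this interval and
bounded there in $L^2(\Omega)$. Hence $g=\dv(K_n*\tau_n)$ is known and bounded on
$[0,t_{j+1}]$. We continue the solution to $[t_j,t_{j+1}]$ by the theorem quoted
above, with data $(\rho_n,\rho_nu_n)(t_j)$. By uniqueness of the paths, this does
not change $\tau_n$ on $[0,t_j]$.

After $n$ steps we have a solution of \eqref{mom} with $R_n=0$, and
\begin{equation}\label{EIn}
E_n(t)+\int_{Q_t}\big(\bS(\nabla u_n)+K_n*\tau_n\big):\nabla u_n\le E(0).
\end{equation}
We have $\int_\Omega\bS(\nabla u_n):\nabla u_n\ge\mu\|\nabla u_n\|_{L^2}^2$ and
\[
\|K_n*\tau_n\|_{L^2(Q_t)}^2\le\|\tau_n\|_{L^2(Q_t)}^2
\le C\Big(1+\int_0^tE_n\,ds\Big).
\]
Gr\"onwall's inequality and Lemma~\ref{lem:press} thus give \eqref{bounds}, and
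Theorem~\ref{thm:comp} yields a weak solution. Since $|\tau_n|^2$ is
equi-integrable, $K_n*\tau_n\to\tau^u$ in $L^2(Q)$. Lower semicontinuity in
\eqref{EIn} gives \eqref{EI}.
\end{proof}

\subsection{Global existence for general stress laws}

\begin{theorem}\label{thm:main}
Let $T>0$, $0\le\rho_0\in L^\infty(\Omega)$ and $\rho_0|u_0|^2\in L^1(\Omega)$,
and let \eqref{A0}--\eqref{A3} hold. Then \eqref{sys}--\eqref{law} has a weak
solution on $(0,T)$, with $\rho\in L^{\gamma+1/12}(Q)$ and
$\tau^u\in L^\infty L^2$. If \eqref{A4} or \eqref{A4alt} holds as well, the
solution satisfies the energy inequality \eqref{EI}.
\end{theorem}

\begin{proof}
The idea is to switch off the stress of a particle once it has become too large,
and to dominate what remains by an artificial pressure. Let $\chi$ be Lipschitz
and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
\chi_n(t,y,\kappa)=\chi\Big(\frac1n\max_{s\le t}
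\frac{|\tau(s,y,\kappa)|}{r(s,y,\kappa)}\Big),\qquad\beta=2\gamma .
\]
For fixed $y$, the functionals $r$, $1/r$ and $\tau$ are bounded on bounded sets
of histories and satisfy \eqref{A1} and \eqref{A2}. Hence so does
$\chi_n\tau-pI$, and its norm is at most $C_n(r+r^{\beta/2})$. Let
$(\rho_n,u_n)$ be the solution given by Proposition~\ref{prop} for this stress
and the pressure $r^\beta/n$. We write $\tilde\tau_n=(\chi_n\tau)^{u_n}$.

\subsubsection*{Energy estimates}
Since $p_n\in L^2(Q)$, integrating \eqref{edot} along the paths gives
\[
-\int_{Q_t}p_n\dv u_n=\Big[\int_\Omega\rho_ne^{u_n}\,dx\Big]_0^t .
\]
With $E_n$ denoting the energy associated with $p$, the inequality of
Proposition~\ref{prop} becomes
\begin{equation}\label{EI2}
E_n(t)+\int_\Omega\frac{\rho_n(t)^\beta}{n(\beta-1)}
+\int_{Q_t}\big(\bS(\nabla u_n)+\tilde\tau_n\big):\nabla u_n
\le E(0)+\frac Cn .
\end{equation}
We use $|\tilde\tau_n|\le|\tau_n|$, Young's inequality and \eqref{taubd}, and
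apply Gr\"onwall's inequality to
$E_n(t)+\frac\mu2\int_{Q_t}|\nabla u_n|^2$. This bounds $E_n$,
$\|\nabla u_n\|_{L^2(Q)}$, $\|\tau_n\|_{L^\infty L^2}$ and
$\|\rho_n^\beta/n\|_{L^\infty L^1}$ uniformly in $n$. Lemma~\ref{lem:press} with
$\Pi=p_n+\rho_n^\beta/n$ then gives
\[
\int_Q\Big(\rho_n^{\gamma+1/12}+\frac1n\rho_n^{\beta+1/12}\Big)\le C .
\]
Thus \eqref{bounds} holds, and $\rho_n^\beta/n\to0$ in $L^q(Q)$ for
$q=1+1/(12\beta)$.

\subsubsection*{Passing to the limit}
Let $B_n$ be the set of labels with $\chi_n(T,y,\kappa_n)<1$. By \eqref{A3},
\[
|\tau|^2/r^2\le C(H+r^{\gamma-1}+Z),
\]
and the right-hand side is at most $CH(y)+C_R$ when $\|\kappa\|\le R$. The last
assertion of Lemma~\ref{lem:flow} therefore gives $m(B_n)\to0$. The same
right-hand side, evaluated at $\kappa_n$, is bounded in $L^1(m)$ uniformly in $t$
and $n$. Hence
\[
\|(\tilde\tau_n-\tau_n)(t)\|_{L^1}\le\int_{B_n}\frac{|\tau|}{r}\,dm
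\le C\,m(B_n)^{1/2}\to0 .
\]
By interpolation, $\tilde\tau_n-\tau_n\to0$ in $L^{3/2}(Q)$. So
Theorem~\ref{thm:comp} applies with $K_n=\delta_0$ and
$R_n=\tilde\tau_n-\tau_n-\rho_n^\beta I/n$, and yields a weak solution.

\subsubsection*{Energy inequality}
The kinetic energy and the viscous dissipation in \eqref{EI2} are weakly lower
semicontinuous. The internal energy is handled by Fatou's lemma and the last
assertion of Theorem~\ref{thm:comp}. It remains to consider the work of the
stress. Under \eqref{A4alt}, $|\tau_n|^2$ is equi-integrable. Then
$\tilde\tau_n\to\tau^u$ in $L^2(Q)$, and the work converges.

Under \eqref{A4}, let $\mathcal W(t,y,\kappa)=\int_0^t\tau:\kappa/r\,ds$. Since
$\chi_n$ takes values in $[0,1]$ and is nonincreasing in time,
\[
\int_0^t\chi_n\,d\mathcal W=\chi_n(t)\mathcal W(t)-\int_0^t\mathcal W\,d\chi_n
\ge-\chi_n(0)\Psi_0\ge-\Psi_0 .
\]
At $\kappa=\kappa_n$, the left-hand side has $m$-integral
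$\int_{Q_t}\tilde\tau_n:\nabla u_n$, and it equals $\mathcal W(t,y,\kappa_n)$
outside $B_n$. By \eqref{A1}, $\mathcal W$ is weakly sequentially continuous in
$\kappa$. So the left-hand side converges in $m$-measure to
$\mathcal W(t,y,\kappa^u)$, and Fatou's lemma gives \eqref{EI}.
\end{proof}

We record what this theorem gives for the models of Section~\ref{sec:model}. The
assumptions are checked in Appendix~\ref{app}.

\begin{corollary}\label{cor}
Let the pressure $a\rho^{\gamma_0}+\mathfrak z\eta^2$ satisfy \eqref{pcond}. For
each law in Table~\ref{tab}, with $\gamma$ in the indicated range and data as in
Sections~\ref{sec:model} and~\ref{sec:prelim}, and for every $T>0$, system
\eqref{sys} has a weak solution satisfying \eqref{EI}. The continuity equation
for $\eta$ and the laws \eqref{M2}--\eqref{M4} hold in the sense of
distributions, with their initial data. The law \eqref{M1} holds along almost
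every particle path.
\end{corollary}

For \eqref{M3}, this removes the assumption of \cite{LP} that the stress is
scalar. The hypotheses on the data differ: we take $\rho_0$ bounded and, when
$\gamma_0<2$, we need $\gamma_0>1$ and $\eta_0$ comparable to $\rho_0$, whereas
\cite{LP} only needs $\rho_0\le C\eta_0$ in that range. For \eqref{M2} and
\eqref{M4}, the corollary gives compressible counterparts of the theorems of
Lions and Masmoudi \cite{LM07,LM00}.

\section*{Conclusion}

We have obtained global weak solutions for compressible fluids with a general
hereditary stress and no stress diffusion. Differential, kinetic and integral
laws are covered by the same proof, because the compactness argument concerns the
history of a particle rather than the variables of a particular model.

The growth condition \eqref{A3} is a real restriction. It excludes the
upper-convected Oldroyd-B model, the non-corotational FENE model, and \eqref{M4}
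with the unbounded modulus $G(\rho)=\rho$. For these laws the energy does not
bound the stress in $L^2(Q)$, and our proof needs this bound to make $V_\tau$
finite. We also make no claim about uniqueness.

\appendix
\section{Additional notes on the stress laws}\label{app}

Under \eqref{pcond}, the pressure $ar^{\gamma_0}+\mathfrak zc(y)^2r^2$ satisfies
\eqref{A0}. Adding a constant multiple of $c(y)rI$ to $\tau$ preserves
\eqref{A1}--\eqref{A3} and \eqref{A4alt}. Below, $D$ and $W$ are the symmetric
and skew parts of $\kappa$.

We use a standard fact on linear systems of ordinary differential equations whose
coefficients and sources depend linearly on $\kappa$, up to factors that are
locally Lipschitz functions of $r$. Their solutions satisfy \eqref{A2}, by
Gr\"onwall's inequality. They satisfy \eqref{A1} because they are bounded in
$H^1(0,T)$ on bounded sets of histories, and every uniform limit solves the
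limiting system.

\medskip\noindent\emph{The law \eqref{M1}.}
For $\|\kappa\|,\|\kappa'\|\le R$, the matrices $F$ stay in a compact subset of
$\{\det F>0\}$, and at $(t,t-s)$
\[
|\Sigma(F)|\le C_R\min\{1,\sqrt s\},\qquad
|\Sigma(F)-\Sigma(F')|\le C_R\min\{1,\sqrt s\}\,\|\kappa-\kappa'\|_{L^2(0,t)} .
\]
This gives \eqref{A2} and, by dominated convergence, \eqref{A1}. For an arbitrary
history, let $I_s=\min\{1,\int_{t-s}^t|\kappa|\}$. Then
$|\Sigma(F(t,t-s))|\le CI_s$. Choose $s'\le\min\{s,t\}$ with
$\int_{t-s'}^t|\kappa|=I_s$. On $(t-s',t)$, we have $r\le e^{\sqrt3}r(t)$, so
$I_s^2\le Cs(1+r(t))Z(t)$. Using $I_s\le I_s^{2\alpha}$ for $s\le1$ and
$I_s\le1$ for $s>1$, we find
\[
|\tau|\le Cr\big(1+(1+r)^\alpha Z^\alpha\big).
\]
By Young's inequality, for every $\eps>0$,
\[
|\tau|^2\le\frac{r^2}{1+r}
\Big(\eps Z+C_\eps(1+r)^{\frac{1+2\alpha}{1-2\alpha}}\Big).
\]
The last exponent is at most $\gamma-1$ when $\gamma\ge2/(1-2\alpha)$. This
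proves \eqref{A3} and \eqref{A4alt}.

\medskip\noindent\emph{The law \eqref{M2}.}
Set $f=r\varphi$, where $\varphi$ solves on $S^2$
\[
\dot\varphi+\dv_\omega\big((I-\omega\otimes\omega)\kappa\omega\,\varphi\big)
=\Delta_\omega\varphi,\qquad\varphi(0)=f_0(y,\cdot)/\rho_0(y).
\]
The estimate
$\frac{d}{dt}\|\varphi\|_{L^2}^2+\|\nabla_\omega\varphi\|_{L^2}^2
\le C|\kappa|^2\|\varphi\|_{L^2}^2$ gives a unique solution, and the same
estimate for a difference gives \eqref{A2}. On bounded sets of histories,
$\varphi$ is bounded in $L^\infty_tL^2\cap L_t^2H^1\cap H^1_tH^{-1}$, hence
relatively compact in $L_t^2L^2\cap C_tH^{-1}$. Together with uniqueness, this
gives \eqref{A1}. Since $\varphi\ge0$ and $\int\varphi\,d\omega=c(y)$, we have
$|\tau|\le Cr$, which implies \eqref{A3} and \eqref{A4alt}.

\medskip\noindent\emph{The law \eqref{M3}.}
Set $\tau=r\mathbb M$, with $\mathbb M(0)=\tau_0/\rho_0$ and
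\[
\dot{\mathbb M}=W\mathbb M-\mathbb MW+\frac{kcI-\mathbb M}{2\lambda_0} .
\]
The commutator is orthogonal to $\mathbb M$. Hence $\mathbb M$ is bounded
independently of $y$ and $\kappa$, and again $|\tau|\le Cr$.

\medskip\noindent\emph{The law \eqref{M4}.}
Set $\tau=\sqrt{rG(r)}\,\mathbb M$, with
$\mathbb M(0)=\tau_0/\sqrt{\rho_0G(\rho_0)}\in L^2(m)$ and
\[
\dot{\mathbb M}=W\mathbb M-\mathbb MW-\frac{\mathbb M}{\lambda_0}
+2\sqrt{G(r)/r}\,D .
\]
Since $G(r)/r\le C/(1+r)$, we have $|\mathbb M|\le|\mathbb M(0)|+C\sqrt Z$. This
gives \eqref{A3} with $H=1+|\mathbb M(0)|^2$. Moreover,
\[
\frac{\tau:\kappa}{r}=\frac{d}{dt}\frac{|\mathbb M|^2}{4}
+\frac{|\mathbb M|^2}{2\lambda_0},
\]
which gives \eqref{A4}. It also shows that the last term on the left of
\eqref{EI} is the gain in stored energy plus the elastic dissipation.

\medskip\noindent\emph{Return to Eulerian variables.}
Suppose that $\dot A=B$ along almost every path, with $\rho A^u\in L^\infty L^2$
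and $\rho B^u\in L^1(Q)$. For a smooth test function $\zeta$, we differentiate
$A\,\zeta(t,X)$ in time and integrate with respect to $m$. This gives
\[
\partial_t(\rho A^u)+\dv(\rho A^uu)=\rho B^u
\]
in the sense of distributions, with the initial datum. We take $A=c$ for $\eta$,
$A=\int\varphi\phi\,d\omega$ with $\phi\in C^\infty(S^2)$ for \eqref{M2}, and
$A=\tau/r$ for \eqref{M3} and \eqref{M4}. In each case,
$|\rho B^u|\le C(\rho+|\tau^u|)(1+|\nabla u|)\in L^1(Q)$. This completes the
proof of Corollary~\ref{cor}.

\end{document}
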